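\documentclass[parskip=half]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate,1]{label={(\roman*)}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\F}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bD}{\mathbb D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
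\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Rigidity of proper divisible domains in flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study cocompact domains of discontinuity in flag manifolds which are bounded in an affine chart, for arbitrary discrete subgroups of a simple Lie group of real rank at least two. We show that they exist only if the parabolic subgroup has abelian unipotent radical. Outside real projective space, and apart from three quaternionic and octonionic families which we leave open, every such domain is a symmetric space in its standard embedding. This proves the rigidity conjecture of van Limbeek and Zimmer for all real Grassmannians, and for all flag manifolds of split, Hermitian and complex groups of higher rank.
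\end{abstract}

\section{Introduction}

Let $G$ be a connected simple Lie group with trivial center and let $\F=G/P$ be one of its flag manifolds. An open subset of $\F$ on which a discrete subgroup $\Gamma\subset G$ acts properly with compact quotient is called a \emph{cocompact domain of discontinuity}. Guichard and Wienhard \cite{GW} and Kapovich, Leeb and Porti \cite{KLP} constructed many of them for Anosov subgroups, by removing from $\F$ a family of Schubert varieties encoded in a balanced ideal. Stecker \cite{Ste} proved that a $\Delta$--Anosov group whose boundary has small dimension admits no others. In particular, all its non--empty cocompact domains are dense.

The Hitchin representations into $\SL(3,\bR)$, discussed in \cite[Section 4.2]{Ste}, show what else can happen. They act cocompactly on a convex domain in $\bR\mathrm P^2$, although $\bR\mathrm P^2$ carries no balanced ideal. This domain is as far from dense as possible. We want to classify all domains of this kind, with no assumption on $\Gamma$.

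\begin{Def}
A non--empty connected open set $\Omega\subset\F$ is a \emph{proper domain} if its closure lies in an affine chart, i.e.\ in the set of flags transverse to some opposite flag. It is \emph{divisible} if it is a cocompact domain of discontinuity for some discrete subgroup of $G$.
\end{Def}

There are two classical sources of examples. Real projective space contains a large variety of divisible convex sets, most of them not homogeneous \cite{Ben}. And if the unipotent radical of $P$ is abelian, then $\F$ is a compact symmetric space, and Nagano \cite{Nag} embedded its non--compact dual as a proper domain $\bD\subset\F$. It is divided by the cocompact lattices of a reductive subgroup $H_\bD\subset G$. For the Grassmannian $\Gr(p,p+q)$ of $p$--planes in $\bR^{p+q}$, the domain $\bD$ consists of the positive definite $p$--planes for a form of signature $(p,q)$.

Van Limbeek and Zimmer conjectured that in higher rank the flexibility of real projective space is an exception, and that all other proper divisible domains are symmetric \cite{vLZ,Zim}. The following cases were known.
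\begin{itemize}
\item Zimmer \cite{Zim} showed that there are no such domains unless $P$ is maximal.
\item Van Limbeek and Zimmer \cite{vLZ} treated domains in $\Gr(p,2p)$ which are convex in an affine chart.
\item Galiay \cite{Gal1} treated the Shilov boundaries of Hermitian groups of tube type, and Chalumeau and Galiay \cite{CG} the Einstein universes. These two results need less than divisibility.
\end{itemize}
More recently, Galiay \cite{Gal2} showed, under additional hypotheses on the domain, that a dividing group in a Nagano space of higher rank cannot be word hyperbolic.

Our first theorem determines the flag manifolds which contain a proper divisible domain.

\begin{Thm}\label{thm:A}
Let $G$ have real rank at least $2$. If $\F=G/P$ contains a proper domain on which some subgroup of $G$ acts cocompactly, then the unipotent radical of $P$ is abelian.
\end{Thm}

The second one identifies the domains.

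\begin{Thm}\label{thm:B}
Let $G$ have real rank at least $2$, and assume that it is not locally isomorphic to $\SL(n,\bH)$, $\Sp(n,n)$ or $E_{6(-26)}$. Let $\Omega$ be a proper divisible domain in a flag manifold $\F$ of $G$ which is not a real projective space. Then $\Omega=g\bD$ for some $g\in G$, and every group dividing $\Omega$ is virtually a cocompact lattice in $gH_\bD g^{-1}$.
\end{Thm}

Neither convexity nor any regularity of $\partial\Omega$ is assumed. The domains are listed in Appendix~\ref{sec:list}. For Grassmannians we get

\begin{Cor}
Let $p,q\geq 2$. Up to the action of $\PGL(p+q,\bR)$, the only proper divisible domain in $\Gr(p,p+q)$ is the symmetric space of $\SO(p,q)$.
\end{Cor}

The space $\bD$ has rank at least $2$ unless $\F$ is a projective space. So we can also say where the phenomenon seen for $\SL(3,\bR)$ occurs among Anosov representations.

\begin{Cor}
Let $G$ be as in Theorem~\ref{thm:B}. If a word hyperbolic subgroup of $G$, for example an Anosov subgroup, divides a proper domain in $\F$, then $\F$ is a real or complex projective space.
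\end{Cor}

\begin{Rem}
The rank assumption is needed, as quasi--Fuchsian groups divide non--symmetric proper domains in the sphere. For the three excluded families of groups, Theorem~\ref{thm:A} leaves only the quaternionic Grassmannians, the Lagrangian Grassmannian of $\Sp(n,n)$ and the octonionic projective plane. We do not settle the conjecture for these. For complex groups, Theorem~\ref{thm:B} follows from Theorem~\ref{thm:A} and known results in K\"ahler geometry.
\end{Rem}

\begin{Rem}
We rescale $\Omega$ near its boundary, as Benz\'ecri \cite{Bz}, Frankel \cite{Fra} and van Limbeek and Zimmer \cite{vLZ} did. The key point is to do so at a point where a ball touches $\partial\Omega$ from inside. There the normal has to be a highest root vector, which gives Theorem~\ref{thm:A}. In the situation of Theorem~\ref{thm:B} the rescaling is moreover forced to follow one specific one--parameter subgroup. Differentiating the nearest point map then produces a bounded orbit of a solvable group in $\Gamma\backslash G$, and Ratner's theorem enlarges this group to a symmetric subgroup of $G$.
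\end{Rem}

\section{Flag manifolds and proper domains}\label{sec:prelim}

From now on $G$ has real rank at least $2$. We use \cite{Kna} as a general reference.

Choose a Cartan involution $\vartheta$, with decomposition $\fg=\fk\oplus\fs$ and maximal compact subgroup $K$, and a maximal abelian subspace $\fa\subset\fs$. We write $(\cdot,\cdot)$ for the Killing form and $\langle X,Y\rangle=-(X,\vartheta Y)$ for the associated scalar product. Let $\Sigma\supset\Sigma^+\supset\Delta$ be the restricted, positive and simple roots, $W$ the Weyl group and $w_0$ its longest element. Let $B=Z_K(\fa)AN$ be the minimal parabolic subgroup and $N^-$ the opposite of $N$. For $\beta\in\Sigma$ we denote by $\beta^\vee\in\fa$ the coroot, by $s_\beta$ the reflection, and by $G_\beta$ the rank one subgroup generated by $\fg_{\pm\beta}$. The highest root is called $\kappa$. Its root space $\fg_\kappa$ is the space of $N$--fixed vectors in $\fg$.

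For $\varnothing\neq\eta\subset\Delta$ let $Z_\eta\in\fa$ be the element on which the roots in $\eta$ take the value $1$ and the other simple roots vanish. The zero, positive and negative eigenspaces of $\ad Z_\eta$ define opposite parabolic subgroups $P_\eta=L_\eta U_\eta$ and $P_\eta^-=L_\eta U_\eta^-$. Let $w_\eta$ be the longest element in the Weyl group of $L_\eta$.

We fix $\theta\subset\Delta$ with $P=P_\theta$ and write $Z$, $L$, $U$, $U^-$ without the index. Let $K_L=K\cap L$, let $\Sigma_U$ be the set of roots of $\fu$, and let $\fg^j$ be the $j$--eigenspace of $\ad Z$. The Lie algebra $\fu^-$ is generated by $\fg^{-1}$. So $U$ is abelian if and only if $\kappa(Z)=1$.

Let $o\in\F$ and $o^*\in\F^*=G/P^-$ be the base points. The Killing form identifies $T_o^*\F$ with $\fu$. The $A$--fixed points of $\F$ correspond to the orbit $WZ$, via $wo\mapsto wZ$. A pair in $\F\times\F^*$ is \emph{transverse} if it lies in the $G$--orbit of $(o,o^*)$. The flags transverse to $o^*$ form the affine chart $U^-o$, and those transverse to $o$ form $Uo^*$. For $\xi\in\F^*$ let $\cZ_\xi\subset\F$ be the set of flags not transverse to $\xi$. Following \cite{Zim}, the \emph{dual} of a proper domain is
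\[\Omega^*=\{\xi\in\F^*\mid \cZ_\xi\cap\Omega=\varnothing\}.\]
It is compact because $\Omega$ is open, and it has non--empty interior because $\Omega$ is proper. It is invariant under the stabilizer of $\Omega$.

\begin{Def}\label{def:D}
Assume that $U$ is abelian. Let $\tau$ be the automorphism of $\fg$ which is $1$ on $\fl$ and $-1$ on $\fu\oplus\fu^-$. Let $H_\bD\subset G$ be the connected subgroup whose Lie algebra is the fixed space of $\vartheta\tau$. Then $\bD=H_\bD\, o$.
\end{Def}

The stabilizer in $G$ of a proper domain acts properly on it \cite{Zim}. For $\bD$, the stabilizer of $o$ in this group is therefore a compact subgroup of $P$ containing the identity component of $K_L$. Hence $H_\bD$ has finite index in the stabilizer of $\bD$, and the last assertion of Theorem~\ref{thm:B} follows from the first.

\section{Normals of a cocompact domain}\label{sec:normals}

This section proves Theorem~\ref{thm:A} (as Theorem~\ref{thm:abelian}). Let $\Omega$ be a proper domain and $\Gamma\subset G$ a subgroup acting cocompactly on it. After a translation, $\Omega$ is a bounded subset of $U^-o$, so $o^*\in\Omega^*$.

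\subsection{Scalings}

\begin{Lem}\label{lem:scaling}
There is a compact set $C\subset G$ with $Co\subset\Omega$ and the following property: for every $u\in U^-$ with $uo\in\Omega$ there is $l\in L$ with $ul\in\Gamma C$. The operator norm of $\Ad(l)$ on $\fu^-$ is bounded independently of $u$ and $l$.
\end{Lem}

\begin{proof}
Choose a compact set $C_0\subset U^-$ with $\Gamma C_0o=\Omega$ and write $uo=\gamma co$ with $\gamma\in\Gamma$ and $c\in C_0$. Then $ul=\gamma cn$ for some $l\in L$ and $n\in U$. Since $ul$ fixes $o^*\in\Omega^*$, we have $no^*\in C_0^{-1}\Omega^*$. This is a compact set of flags transverse to $o$. So $n$ lies in a fixed compact set $C_1\subset U$, and we take $C=C_0C_1$.

The sets $c^{-1}\Omega$ with $c\in C$ contain a common neighborhood $\mathcal U$ of $o$. If $ul\in\Gamma C$, then $l\,\mathcal U\subset u^{-1}\Omega$, and the latter sets are uniformly bounded in $U^-o$. This bounds $\Ad(l)$ on $\fu^-$.
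\end{proof}

We fix $C$ and call such an $l$ a \emph{scaling at} $uo$. Note that $C^{-1}\Omega^*$ is a compact subset of $Uo^*$. By a \emph{KAK--decomposition} of a scaling we mean $l=ke^{A}k'$ with $k,k'\in K_L$ and $A\in\fa$, where $\beta(A)\geq0$ for the positive roots $\beta$ of $L$. The singular values of $\Ad(l)$ on $\fu^-$ are the numbers $e^{-\beta(A)}$ with $\beta\in\Sigma_U$. By Lemma~\ref{lem:scaling}, all simple roots are thus uniformly bounded below on $A$.

The next lemma says that a divergent sequence forces a whole family of Schubert varieties out of $\Omega$. Arguments of this kind are central in \cite{KLP} and \cite{Ste}.

\begin{Lem}\label{lem:dual}
Let $u_n\to u$ in $U^-$ with $u_no\in\Omega$ and $uo\in\partial\Omega$, and let $l_n=k_ne^{A_n}k_n'$ be a scaling at $u_no$. After passing to a subsequence, $k_n$ converges to some $k$, and there is a non--empty $\eta\subset\Delta$ such that $\alpha(A_n)\to\infty$ for $\alpha\in\eta$ while $\alpha(A_n)$ converges for $\alpha\in\Delta\setminus\eta$. With $h=uk$ and $w=w_\eta w_0$, the set
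\[\{b\in B\mid hbw\,o^*\in\Omega^*\}\]
has non--empty interior in $B$.
\end{Lem}

\begin{proof}
Write $u_nl_n=\gamma_nc_n$ with $\gamma_n\in\Gamma$ and $c_n\in C$. We can assume that $k_n$, $k_n'$ and $c_n$ converge, and that each $\alpha(A_n)$ converges or tends to $\infty$. If $\eta$ were empty, $u_nl_n$ would converge, and $uo$ would lie in $u_nl_n\,\mathcal U\subset\Omega$ for large $n$.

There is a non--empty open set $O\subset\F^*$ contained in $k_n'c_n^{-1}\Omega^*$ for all large $n$. Then $u_nk_ne^{A_n}O\subset\Omega^*$. The point $w_0o^*$ is fixed by $B$, and its $N^-$--orbit is open and dense. Decompose an element of $N^-$ as $n_2n_1$ with $n_2\in U_\eta^-$ and $n_1\in N^-\cap L_\eta$. Conjugation by $e^{A_n}$ contracts $U_\eta^-$ to the identity and converges to an automorphism of $N^-\cap L_\eta$. So the limits of $e^{A_n}\xi$, for $\xi\in O\cap N^-w_0o^*$, fill a non--empty open subset of $L_\eta w_0o^*$. As $\Omega^*$ is closed, this subset lies in $h^{-1}\Omega^*$. Finally, $B$ preserves the flag manifold $L_\eta w_0o^*$ of $L_\eta$, and $Bw\,o^*$ is its open dense orbit.
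\end{proof}

\subsection{Inner normals}

\begin{Def}
A non--zero covector $\nu$ at $x\in\partial\Omega$ is an \emph{inner normal} if there is a smooth function $\varphi$ near $x$ with $\varphi(x)=0$, $d_x\varphi=\nu$ and $\{\varphi>0\}\subset\Omega$.
\end{Def}

An inner normal vanishes on the tangent space of every submanifold through $x$ which is disjoint from $\Omega$. Indeed, on such a submanifold $\varphi$ has a maximum at $x$.

\begin{Prop}\label{pro:normal}
In the setting of Lemma~\ref{lem:dual}, assume that $\nu$ is an inner normal at $uo$. Then
\begin{enumerate}
\item $h^*\nu\in\fg_\kappa$,
\item $h^{-1}\Omega^*$ intersects $Bs_\kappa o^*$,
\item $\gamma(A_n)$ is bounded for every root $\gamma\in\Sigma_U$ orthogonal to $\kappa$.
\end{enumerate}
\end{Prop}

\begin{proof}
On the orbit $WZ$, the function $\langle\cdot,Z_\eta\rangle$ attains its minimum at $w_0Z$, and hence at $wZ$. Non--zero dominant elements have positive scalar product, since $\Sigma$ is irreducible. So this minimum is negative, while $\langle Z,Z_\eta\rangle>0$. In particular $wo\neq o$.

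For an indivisible root $\beta\in\Sigma_U$, the orbit $G_\beta o$ is an $A$--invariant sphere with tangent space $\fg_{-\beta}+\fg_{-2\beta}$ at $o$. Its only $A$--fixed points are $o$ and $s_\beta o$. The complement of $\cZ_{wo^*}$ is $wU^-o$, which is contracted to $wo$ by a one--parameter subgroup of $A$. Hence
\[G_\beta o\subset\cZ_{wo^*}\qquad\text{unless}\qquad s_\beta Z=wZ.\]
The last equation holds for at most one such $\beta$.

By Lemma~\ref{lem:dual}, $hb\,\cZ_{wo^*}$ is disjoint from $\Omega$ for all $b$ in a non--empty open subset of $B$. So for these $b$, the covector $\Ad(b^{-1})h^*\nu\in\fu$ annihilates the tangent spaces of all the spheres contained in $\cZ_{wo^*}$. As $\nu\neq0$, there is an indivisible root $\mu\in\Sigma_U$ with $s_\mu Z=wZ$, and
\[\Ad(b^{-1})h^*\nu\in\fg_\mu+\fg_{2\mu}.\]
Fix one such $b$. By analyticity, the $AN$--invariant subspace $\fe$ generated by $\Ad(b^{-1})h^*\nu$ is contained in $\fg_\mu+\fg_{2\mu}$.

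We claim that $\fe$ lies in a single root space. This is clear if $2\mu$ is not a root. Otherwise $\Sigma$ is of type $BC_r$ with $r\geq2$, and $\mu=e_i$ in the usual notation. Let $j\neq i$. By the representation theory of $\mathfrak{sl}_2$, every non--zero $X\in\fg_{e_i}$ satisfies $[X,\fg_{e_j}]=\fg_{e_i+e_j}\neq0$. So $\fe\cap\fg_\mu=0$, and $A$--invariance gives $\fe\subset\fg_{2\mu}$.

An $N$--invariant subspace of a root space is fixed by $N$, so $\fe\subset\fg_\kappa$. Since $B$ preserves $\fg_\kappa$, this proves (i). It also shows $wZ=s_\kappa Z$, and therefore $wo^*=s_\kappa o^*$, which proves (ii).

If $\gamma\in\Sigma_U$ is orthogonal to $\kappa$, then $s_\gamma wZ=wZ-\gamma(Z)\gamma^\vee$ with $\gamma(Z)>0$. The minimality of $wZ$ gives $\gamma(Z_\eta)\leq0$. So $\gamma$ lies in the span of $\Delta\setminus\eta$, which proves (iii).
\end{proof}

\begin{Thm}\label{thm:abelian}
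The group $U$ is abelian.
\end{Thm}

\begin{proof}
Assume that $\kappa(Z)\geq2$, so that $\fg_\kappa$ annihilates $\fg^{-1}$. We identify $U^-o$ with $U^-$ and use exponential coordinates. Let $X$ be a left--invariant vector field with value in $\fg^{-1}$. Since $K_L$ preserves $\fg^{-1}$, Proposition~\ref{pro:normal}(i) shows that all inner normals annihilate $X$.

We now use an argument of Bony \cite{Bon}. Let $d$ be the Euclidean distance to the complement of $\Omega$. If $x$ is a point of the complement nearest to $p\in\Omega$, then $\langle p-x,\cdot\rangle$ is an inner normal at $x$. So
\[|\langle X(p),p-x\rangle|=|\langle X(p)-X(x),p-x\rangle|\leq c\,d(p)^2\]
for a constant $c$. Along an integral curve of $X$ in $\Omega$, the Lipschitz function $d^2$ thus has derivative of absolute value at most $2c\,d^2$ almost everywhere. So the curve never leaves $\Omega$. Hence $\Omega$ is invariant under right multiplication by $\exp\fg^{-1}$, which generates $U^-$. This contradicts the boundedness of $\Omega$.
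\end{proof}

\section{Bounded orbits}\label{sec:orbits}

We keep the notation of Section~\ref{sec:normals}. In this section and in Section~\ref{sec:symmetric} we assume in addition that
\begin{equation}\label{eq:assumptions}
\text{$\Gamma$ is discrete,}\qquad \dim\fg_\kappa=1,\qquad\text{$\F$ is not a projective space.}
\end{equation}
We identify the chart $U^-o$ with the Euclidean space $V=\fu^-$. Then $U^-$ acts by translations, $L$ acts linearly, and $K_L$ acts by isometries.

\subsection{Roots and photons}

Let $\fg_{(j)}$ and $\fl_{(j)}$ be the $j$--eigenspaces of $\ad\kappa^\vee$ in $\fg$ and $\fl$. Then $\fg_{(\pm2)}=\fg_{\pm\kappa}$ and $\fl=\fl_{(-1)}\oplus\fl_{(0)}\oplus\fl_{(1)}$. We set
\[a_t=\exp(t\kappa^\vee),\qquad V_j=V\cap\fg_{(-j)},\qquad\Sigma_j=\{\beta\in\Sigma_U\mid\beta(\kappa^\vee)=j\}.\]
So $V=V_2\oplus V_1\oplus V_0$, the space $V_2=\fg_{-\kappa}$ is a line, and $a_t$ acts on $V_j$ by $e^{-jt}$.

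Let $E\in V_2$ be a unit vector. The map $\ad E\colon\fg_{(1)}\to\fg_{(-1)}$ is an isomorphism, and it maps $\fl_{(1)}$ onto $V_1$. Hence $\fg_{(-1)}=V_1\oplus\fl_{(-1)}$ has dimension $2\dim V_1$. The brackets $\fg_{(\pm1)}\times\fg_{(\pm1)}\to\fg_{(\pm2)}$ are symplectic forms. Since $V_2$ generates $V$ under the root spaces of $\fl$, we also have
\begin{equation}\label{eq:generate}
[\fl_{(1)},V_1]=V_0.
\end{equation}

As $U$ is abelian, $\theta$ consists of one long simple root $\alpha$. It is conjugate to $\kappa$ under the Weyl group of $L$. The next lemma is the reason for excluding projective spaces.

\begin{Lem}\label{lem:roots}
For every $\beta\in\Sigma_1$ there is $\gamma\in\Sigma_0$ such that $\beta'=\kappa+\gamma-\beta$ lies in $\Sigma_1$. We can arrange that $\beta'$ is long if $\beta$ is long, and that $\beta'=\beta$ if $\beta$ is short.
\end{Lem}

\begin{proof}
We go through the possible pairs $(\Sigma,\alpha)$.
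\begin{itemize}
\item For $(A_{n-1},\alpha_p)$ we have $\kappa=e_1-e_n$ and $2\leq p\leq n-2$. Take $\gamma=e_2-e_j$ if $\beta=e_1-e_j$, and $\gamma=e_i-e_{n-1}$ if $\beta=e_i-e_n$.
\item For $(B_n,\alpha_1)$ and $(D_n,\alpha_1)$ we have $\kappa=e_1+e_2$. Take $\gamma=e_1-e_2$.
\item For $(C_n,\alpha_n)$ we have $\kappa=2e_1$ and $\beta=e_1+e_j$. Take $\gamma=2e_j$.
\item For $(D_n,\alpha_n)$ with $n\geq4$ we have $\kappa=e_1+e_2$ and $\beta=e_i+e_j$ with $i\leq2<j$. Take $\gamma=e_j+e_k$ with $k\notin\{1,2,j\}$.
\item For $E_6$ and $E_7$ the set $\Sigma_0$ is non--empty. By \eqref{eq:generate}, some $\gamma\in\Sigma_0$ has the form $\beta-\delta$ with $\beta\in\Sigma_1$ and $\delta$ a root of $\fl_{(1)}$. Then $\beta'=\kappa-\delta\in\Sigma_1$. The stabilizer of $\kappa$ in the Weyl group of $L$ acts transitively on the $10$, respectively $16$, elements of $\Sigma_1$.\qedhere
\end{itemize}
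\end{proof}

Let $\cC=L\cdot V_2=K_L\cdot V_2$, a closed cone in $V$. As in \cite{BGLPW,Gal1}, the translates of the circle $G_\kappa o=\overline{V_2}$ are called \emph{photons}.

\begin{Lem}\label{lem:photon}
The closure of a proper domain contains no photon. There is $R>0$ such that $|v|\leq R$ whenever $v\in\cC$ and the segment $[-v,v]$ lies in $c^{-1}\Omega$ for some $c\in C$.
\end{Lem}

\begin{proof}
The photon $G_\alpha o=P_{\Delta\setminus\{\alpha\}}\,o$ is $U$--invariant. So the photons through $o$ are its $L$--translates, which are the closures of the lines in $\cC$. Every photon meeting $V$ therefore contains an affine line, and no photon lies in a bounded subset of an affine chart. If there were no bound $R$, a limit of segments would give a photon in $c^{-1}\overline\Omega$ for some $c\in C$.
\end{proof}

\subsection{The scaling along a normal}

For $m\in\mathbb N$ let $C_m$ be the compact set of products $cl$, where $c\in C$, $l\in L$ and $\|\Ad(l)^{\pm1}\|\leq m$. It is invariant under right multiplication by $K_L$, and $C_mo\subset\Omega$.

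\begin{Prop}\label{pro:ray}
Let $x\in V\setminus\Omega$ be a point nearest to $p\in\Omega$, and let $d=|p-x|$. Then $p-x=d\,kE$ for some $k\in K_L$ and some unit vector $E\in V_2$. For any such $k$ and $E$ there is $m$ with
\begin{equation}\label{eq:ray}
\exp(x)\,k\,a_t\exp(E)\in\Gamma C_m\qquad\text{for all } t\geq m.
\end{equation}
\end{Prop}

\begin{proof}
Apply Proposition~\ref{pro:normal} to the inner normal $\langle p-x,\cdot\rangle$ and any sequence converging to $x$. It yields $k$ with $p-x\in kV_2$. An element of $K_L$ preserving $V_2$ commutes with $a_t$, so it suffices to prove \eqref{eq:ray} for this $k$. The map $\exp(x)k$ is an isometry of $V$. After translating $\Omega$ and $C$ and conjugating $\Gamma$, we can thus assume $x=0$ and $k=1$. Then $\Omega$ contains the open ball of radius $d$ around $dE$, and $\Omega^*$ contains a point $\xi\in Bs_\kappa o^*$.

Let $t$ be large and $\eps=e^{-2t}$. Let $l_t=k_te^{A_t}k_t'$ be a scaling at $\eps E$. As $\exp(\eps E)\,a_t=a_t\exp(E)$, we have to show that $a_t^{-1}l_t$ is bounded in $L$. Below, $c$ denotes positive constants independent of $t$.

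\emph{An estimate from inside.} For a unit vector $v$ and $\eps<d/4$, the point $\eps E+sv$ lies in the ball as soon as $|s\langle v,E\rangle|\leq\eps/2$ and $s^2\leq d\eps/4$. We apply $(\exp(\eps E)l_t)^{-1}$ to this segment. Lemma~\ref{lem:photon} then gives
\begin{equation}\label{eq:inside}
|l_t^{-1}v|\leq c\left(\eps^{-1}|\langle v,E\rangle|+\eps^{-1/2}|v|\right)\qquad\text{for all } v\in\cC.
\end{equation}

\emph{An estimate from outside.} The positive roots which are positive on $s_\kappa Z=Z-\kappa^\vee$ are those in $\Sigma_0$. Hence $\xi=\exp(\zeta)s_\kappa o^*$ for some $\zeta\in\bigoplus_{\gamma\in\Sigma_0}\fg_\gamma$. This element commutes with $G_\kappa$. A computation in $G_\kappa$, which is locally isomorphic to $\SL(2,\bR)$, now shows
\[\exp(-\eps E)\,\xi=\exp(\zeta+\eps^{-1}F)\,o^*\]
for a fixed non--zero $F\in\fg_\kappa$. The point $l_t^{-1}\exp(-\eps E)\,\xi$ lies in the compact set $C^{-1}\Omega^*\subset Uo^*$. So $\Ad(l_t^{-1})(\zeta+\eps^{-1}F)$ is bounded. The action of $l_t^{-1}$ on $\fu$ is dual to that of $l_t$ on $V$, and is bounded by Lemma~\ref{lem:scaling}. Therefore $|\Ad(l_t^{-1})F|\leq c\eps$. Applying $\vartheta$, this becomes
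\begin{equation}\label{eq:outside}
|e^{A_t}k_t^{-1}E|\leq c\eps.
\end{equation}

\emph{The singular values.} The smallest singular value of $l_t$ on $V$ is $e^{-\kappa(A_t)}$. By \eqref{eq:outside}, and by \eqref{eq:inside} with $v=k_tE$, we get $\kappa(A_t)=2t+O(1)$. Proposition~\ref{pro:normal}(iii), applied to arbitrary sequences $t_n\to\infty$, gives $\gamma(A_t)=O(1)$ for $\gamma\in\Sigma_0$.

Let $\beta\in\Sigma_1$ be long. Then $\exp(\fg_{\kappa-\beta})E=E+\fg_{-\beta}$, so the plane $\fg_{-\kappa}\oplus\fg_{-\beta}$ lies in $\cC$. Its image under $k_t$ contains a unit vector $v$ orthogonal to $E$, and $|l_t^{-1}v|\geq e^{\beta(A_t)}$. So \eqref{eq:inside} gives $\beta(A_t)\leq t+O(1)$.

On the other hand, for every $\beta\in\Sigma_1$ the root $\beta'$ of Lemma~\ref{lem:roots} satisfies
\[\beta(A_t)+\beta'(A_t)=2t+O(1).\]
It follows that $\beta(A_t)=t+O(1)$ for all $\beta\in\Sigma_1$, long or short. As $\Sigma_U$ spans $\fa^*$, we conclude that $A_t-t\kappa^\vee$ is bounded.

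\emph{The axes.} Now \eqref{eq:outside} shows that $k_t^{-1}E$ has distance $O(e^{-t})$ from $V_2$. So $k_t=\exp(X_t)m_t$, where $m_t\in K_L$ preserves $V_2$ and $X_t\in\fk\cap\fl$ has norm $O(e^{-t})$. The eigenvalues of $\ad\kappa^\vee$ on $\fl$ lie in $\{-1,0,1\}$, and $m_t$ commutes with $a_t$. Hence $a_t^{-1}k_ta_t$ is bounded, and so is $a_t^{-1}l_t$.
\end{proof}

\subsection{A solvable group}

\begin{Prop}\label{pro:solvable}
There are an abelian subalgebra $\fv\subset\fg_{(-1)}$ of dimension $\dim V_1$, a unit vector $E\in V_2$, an element $g\in G$ and $m\in\mathbb N$ such that the group $S=\exp(\fv)\{a_t\mid t\in\bR\}$ satisfies
\[gS\exp(E)\subset\Gamma C_m.\]
\end{Prop}

\begin{proof}
Fix $m$ and one of the two unit vectors $E\in V_2$. Consider the points $p\in\Omega$ for which there are $x$ and $k$ as in Proposition~\ref{pro:ray} satisfying \eqref{eq:ray}. They form a closed subset of $\Omega$, and these countably many subsets cover $\Omega$. By Baire's theorem one of them contains a non--empty open set $O$. For $p\in O$ we choose corresponding $x(p)$ and $k(p)$, and put $n(p)=k(p)E$.

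The distance $d$ to $V\setminus\Omega$ is locally semiconcave on $\Omega$, and $n(p)$ is a supergradient of $d$ at $p$. By Alexandrov's theorem \cite[Theorem 14.25]{Vil}, at almost every point $d$ has a second order expansion and its superdifferential is differentiable. Let $p_0\in O$ be such a point and $d_0=d(p_0)$. After a translation we can assume $x(p_0)=0$ and $k(p_0)=1$. There is then a symmetric endomorphism $Q$ of $V$ such that at $p=p_0+v$
\[d=d_0+\langle E,v\rangle+\tfrac12\langle Qv,v\rangle+o(|v|^2),\qquad n=E+Qv+o(|v|).\]
The image of $Q$ lies in the tangent space of $K_L\cdot E$, which is $V_1$.

We have $x=v-dn+d_0E$. As $n$ and $E$ are unit vectors, the expansions give
\begin{equation}\label{eq:trapezoid}
\langle n+E,x\rangle=\langle n+E,v\rangle-(d-d_0)(1+\langle n,E\rangle)=o(|v|^2).
\end{equation}
Now fix $v\in V_1$, put $v'=v-d_0Qv\in V_1$, and consider $p_t=p_0+e^{-t}v$ for $t\to\infty$. Then $x(p_t)=e^{-t}v'+o(e^{-t})$, and \eqref{eq:trapezoid} shows
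\[\langle E,x(p_t)\rangle=-\tfrac12e^{-2t}\langle Qv,v'\rangle+o(e^{-2t}).\]
Therefore
\begin{equation}\label{eq:xlimit}
a_t^{-1}\exp(x(p_t))\,a_t\to\exp\left(v'-\tfrac12\langle Qv,v'\rangle E\right).
\end{equation}

For $y\in V_1$ let $Y_y\in\fl_{(-1)}$ be the unique element with $[\vartheta Y_y,E]=y$. The adjoint of $\ad Y_y$ is $-\ad\vartheta Y_y$, so
\begin{equation}\label{eq:bracket}
[y',Y_y]=\langle y',y\rangle E\qquad\text{for all }y,y'\in V_1.
\end{equation}
Changing $k(p_t)$ by an element of $K_L$ fixing $E$ does not affect \eqref{eq:ray}. So we can assume $k(p_t)=\exp(Y_y+\vartheta Y_y)$ with $y=e^{-t}Qv+o(e^{-t})$. Then $a_t^{-1}k(p_t)a_t\to\exp(Y_{Qv})$. We combine this with \eqref{eq:xlimit}. By \eqref{eq:bracket} the terms in $V_2$ cancel in the Baker--Campbell--Hausdorff formula, and we obtain
\begin{equation}\label{eq:limit}
a_t^{-1}\exp(x(p_t))\,k(p_t)\,a_t\to\exp(X_v),\qquad X_v=v-d_0Qv+Y_{Qv}\in\fg_{(-1)}.
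\end{equation}
The linear map $v\mapsto X_v$ is injective on $V_1$. Its image $\fv$ is abelian, by \eqref{eq:bracket} and the symmetry of $Q$.

By \eqref{eq:ray} at $p_0$, there are $t_n\to\infty$ and $\gamma_n\in\Gamma$ such that $\gamma_na_{t_n}$ converges to some $g\in G$. For $v\in V_1$ and $s\in\bR$, the element $g\exp(X_v)a_s\exp(E)$ is, by \eqref{eq:limit}, the limit of
\[\gamma_n\exp(x(p_{t_n}))\,k(p_{t_n})\,a_{t_n+s}\exp(E).\]
For large $n$ these elements lie in the closed set $\Gamma C_m$.
\end{proof}

\subsection{A unimodularity argument}

We use Ratner's measure classification \cite{Rat} in the following form. Let $\Gamma\subset G$ be discrete, and let $\mu$ be a probability measure on $\Gamma\backslash G$ which is invariant and ergodic for a connected unipotent subgroup. Then $\mu$ is the invariant measure on a closed orbit of the identity component of its stabilizer. The recurrence argument in the next proof is also known; compare \cite{Moz,MT}.

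Let $q=\exp(E)o\in\F$.

\begin{Lem}\label{lem:ratner}
After replacing $\Omega$ by a translate, there is a connected Lie subgroup $H\subset G$ with Lie algebra $\fh$ such that
\begin{enumerate}
\item $\fh$ contains $\fv$ and $\kappa^\vee$, and $\ad\kappa^\vee$ has trace $0$ on $\fh$,
\item $Hq\subset\Omega$, and for every compact $\mathcal K\subset\Omega$ the set $\{h\in H\mid hq\in\mathcal K\}$ is bounded in $G$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\mathcal Y$ be the closure of $\Gamma gS$ in $\Gamma\backslash G$. It is compact, and all its points $\Gamma g'$ satisfy $g'\exp(E)\in\Gamma C_m$. Since $S$ is solvable, $\mathcal Y$ carries an $S$--invariant probability measure. Decompose it into $\exp(\fv)$--ergodic components $\mu_y$. For almost every $y$, the measure $\mu_y$ is the invariant measure on a closed orbit $yH_y\subset\mathcal Y$ of a connected group $H_y\supset\exp(\fv)$.

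Let $\omega_y\in\bigwedge\fg$, defined up to sign, be the exterior product of a basis of the Lie algebra $\fh_y$ which has volume $1$ for the Haar measure inducing $\mu_y$. As $a_1$ normalizes $\exp(\fv)$, we have $\omega_{ya_1}=\pm\Ad(a_1^{-1})\omega_y$ almost everywhere. By Poincar\'e recurrence, for almost every $y$ the sequence $\Ad(a_n)\omega_y$ has bounded subsequences both for $n\to\infty$ and for $n\to-\infty$. But $\Ad(a_t)$ is diagonalizable with positive eigenvalues, so it fixes $\omega_y$. This means that $\ad\kappa^\vee$ preserves $\fh_y$ and has trace $0$ on it.

Choose such a point $y=\Gamma g'$ and let $H=H_y\{a_t\mid t\in\bR\}$. Then (i) holds and $yH\subset\mathcal Y$. So for $h\in H$ we can write $g'h\exp(E)=\gamma c$ with $\gamma\in\Gamma$ and $c\in C_m$. It follows that $g'hq=\gamma co\in\Omega$. As $\Gamma$ acts properly on $\Omega$, only finitely many $\gamma$ occur if this point stays in a compact subset of $\Omega$. So (ii) holds for $g'^{-1}\Omega$.
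\end{proof}

\section{The symmetric domain}\label{sec:symmetric}

We continue to assume \eqref{eq:assumptions}, and take $\Omega$ and $H$ as in Lemma~\ref{lem:ratner}. Then $\fh$ is the sum of the spaces $\fh_j=\fh\cap\fg_{(j)}$. The isotropy algebra $\fh_q$ generates a relatively compact subgroup of $G$. So it contains no non--zero nilpotent element, and the Killing form is negative definite on it.

The vector field of $X\in\fg$ has as its value at $q$ the $V$--component of $\Ad(\exp(-E))X$. We denote this value by $X(q)$. Decomposing $X$ along $\fu^-\oplus\fl\oplus\fu$, we find:
\begin{equation}\label{eq:values}
\begin{aligned}
&\text{for $X\in\fg_{(-1)}$,} && \text{$X(q)\in V_1$ is the $V$--component of $X$;}\\
&\text{for $X\in\fg_{(1)}$,} && \text{$X(q)=[Y,E]\in V_1$, where $Y$ is the $\fl$--component of $X$;}\\
&\text{for $X\in\fg_{(0)}$,} && \text{$X(q)$ is the $V$--component of $X$ modulo $V_2$.}
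\end{aligned}
\end{equation}

\begin{Lem}\label{lem:pairing}
We have $\fh_{\pm2}=0$. Evaluation at $q$ maps both $\fh_1$ and $\fh_{-1}$ isomorphically onto $V_1$, and the Killing form pairs these two spaces perfectly.
\end{Lem}

\begin{proof}
The orbits of $q$ under $\exp\fg_\kappa$ and $\exp\fg_{-\kappa}$ are dense in a photon. So $\fh_{\pm2}=0$ by Lemma~\ref{lem:photon}. The elements of $\fh_{\pm1}$ are nilpotent, so evaluation $\fh_{\pm1}\to V_1$ is injective. As $\fv\subset\fh_{-1}$, it is bijective on $\fh_{-1}$. The trace condition gives $\dim\fh_1=\dim\fh_{-1}$, so it is bijective on $\fh_1$ as well.

For every non--zero $X\in\fh_{-1}$ there is thus $X'\in\fh_1$ with $X+X'\in\fh_q$. Then $2(X,X')=(X+X',X+X')<0$.
\end{proof}

\begin{Lem}\label{lem:involution}
There is an involutive automorphism $\sigma$ of $\fg$ whose fixed algebra satisfies
\[\fh_{-1}+\bR\kappa^\vee+\fh_1\subset\fg^\sigma\subset\fh.\]
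\end{Lem}

\begin{proof}
Let $\fg_{\mathrm{odd}}=\fg_{(-1)}\oplus\fg_{(1)}$ and $\fm=\fh_{-1}\oplus\fh_1$. Let $s\in G_\kappa$ represent $s_\kappa$. It acts on $\fg_{(1)}$ as a multiple of $\ad E$ and on $\fg_{(-1)}$ as a multiple of $\ad\vartheta E$. Hence
\[\fm'=\Ad(s)\fm=[E,\fh_1]\oplus[\vartheta E,\fh_{-1}].\]
Since $\fh_{\pm2}=0$, the spaces $\fh_{\pm1}$ are abelian. So $\fm'$ is Killing orthogonal to $\fm$. The Killing form is non--degenerate on $\fm$ by Lemma~\ref{lem:pairing}, and counting dimensions gives $\fg_{\mathrm{odd}}=\fm\oplus\fm'$.

Both $\fm$ and $\fm'$ are closed under the triple bracket $[[\cdot,\cdot],\cdot]$. So the $4$--linear form $([X_1,X_2],[X_3,X_4])$ vanishes if three arguments lie in one of these spaces and the remaining one lies in the other. It follows that the map $\sigma$ which is $1$ on $\fm$ and $-1$ on $\fm'$ preserves the triple bracket of $\fg_{\mathrm{odd}}$. This is Leung's criterion for reflective submanifolds \cite{Leu}.

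As $\fg$ is simple, its even part equals $[\fg_{\mathrm{odd}},\fg_{\mathrm{odd}}]$ and acts faithfully on $\fg_{\mathrm{odd}}$. Therefore $\sigma$ extends to an automorphism of $\fg$, with
\[\fg^\sigma=\fm+[\fm,\fm]+[\fm',\fm'].\]
It fixes $\kappa^\vee$ because it preserves $\fg_{(1)}$ and $\fg_{(-1)}$. Finally, $[\fm',\fm']=\Ad(s)[\fh_1,\fh_{-1}]\subset\Ad(s)\fh_0$. Since $\dim\fg_\kappa=1$, the space $\fg_{(0)}$ is the sum of $\bR\kappa^\vee$ and the centralizer of $G_\kappa$. As $\kappa^\vee\in\fh_0$, we get $\Ad(s)\fh_0=\fh_0$.
\end{proof}

Let $H_\sigma\subset H$ be the connected subgroup with Lie algebra $\fg^\sigma$. It is closed in $G$.

\begin{Lem}\label{lem:transitive}
The group $H_\sigma$ acts transitively on $\Omega$.
\end{Lem}

\begin{proof}
The tangent space of $H_\sigma q$ at $q$ contains $V_2$, because $\kappa^\vee\in\fg^\sigma$. It contains $V_1$ by Lemma~\ref{lem:pairing}. That lemma and \eqref{eq:values} also show that every $Y\in\fl_{(1)}$ is the $\fl$--component of some $X\in\fh_1$, and that every $v\in V_1$ is the $V$--component of some $X'\in\fh_{-1}$. Then $[X,X'](q)=[Y,v]$ modulo $V_2$. So by \eqref{eq:generate} the tangent space contains $V_0$ too.

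The orbit is thus open. It is closed in $\Omega$ by Lemma~\ref{lem:ratner}(ii), and $\Omega$ is connected.
\end{proof}

\begin{Thm}\label{thm:real}
Under the assumptions \eqref{eq:assumptions}, $\Omega$ is a translate of $\bD$.
\end{Thm}

\begin{proof}
Let $\fp_q$ be the isotropy algebra of $q$ in $\fg$ and $\fu_q$ its nilradical, which is its Killing orthogonal complement. As $\fg^\sigma+\fp_q=\fg$, no non--zero element of $\fu_q$ satisfies $\sigma X=-X$. Let $X\in\fu_q\cap\sigma\fp_q$. Then $X+\sigma X$ lies in $\fh_q$, and it is isotropic since $X$ is orthogonal to both $X$ and $\sigma X$. So $\sigma X=-X$, and hence $X=0$. This shows that $\sigma\fp_q$ is opposite to $\fp_q$.

Let $Z_q$ be the conjugate of $Z$ belonging to this pair of opposite parabolic subalgebras. Then $\sigma Z_q=-Z_q$, so $\sigma$ commutes with the corresponding conjugate $\tau_q$ of $\tau$. Choose a Cartan involution commuting with $\sigma$ and $\tau_q$. It preserves the centralizer of $Z_q$, in which $Z_q$ is a central hyperbolic element, so it maps $Z_q$ to $-Z_q$. Conjugating first by $G$ and then by $K$, we can assume that this Cartan involution is $\vartheta$ and that $q=o$. Then $Z_q=Z$ and $\tau_q=\tau$.

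The Killing form is positive definite on $\fl\cap\fs$ and negative definite on $\fg^\sigma\cap\fl$. So $\sigma=-1$ on $\fl\cap\fs$. The involution $\sigma\vartheta$ is therefore the identity on the subalgebra generated by $\fl\cap\fs$, which contains $\fa$ and all root spaces of $\fl$. In particular it acts on the line $V_2$ by a sign. It acts by the same sign on $V$, which is generated by $V_2$ under these root spaces, and by duality on $\fu$. Since $V$ and $\fu$ generate $\fg$, we get $\sigma=\vartheta$ or $\sigma=\vartheta\tau$. The first case is impossible because $\Omega$ is not compact. So $H_\sigma=H_\bD$, and Lemma~\ref{lem:transitive} gives $\Omega=\bD$.
\end{proof}

\section{The classification}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Theorem~\ref{thm:A}, $U$ is abelian. So some simple root has coefficient $1$ in $\kappa$, and $\Sigma$ is of type $A$, $B$, $C$, $D$, $E_6$ or $E_7$. Among the simple groups of rank at least $2$ with such a root system, those with $\dim\fg_\kappa>1$ are the complex groups and the three excluded families \cite[Appendix C]{Kna}. If $\dim\fg_\kappa=1$, Theorem~\ref{thm:real} applies.

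It remains to treat complex $G$. Then $\F$ is an irreducible Hermitian symmetric space of compact type and of complex dimension at least $2$. We use two known results on compact complex manifolds with a $(G,\F)$--structure.
\begin{enumerate}
\item If such a manifold has a K\"ahler--Einstein metric with negative Einstein constant, then it is biholomorphic to a quotient of the bounded symmetric domain $\bD$. This is due to Kobayashi and Ochiai \cite{KO1,KO2}.
\item On a compact quotient of $\bD$, the standard $(G,\F)$--structure is the only one compatible with the complex structure. This is due to Mok and Yeung in rank one and to Klingler in general \cite{Kli}.
\end{enumerate}
A group $\Gamma$ dividing $\Omega$ is finitely generated and linear, so we can assume that it is torsion--free. The Bergman kernel of the bounded domain $\Omega$ defines a metric of positive curvature on the canonical bundle of $\Gamma\backslash\Omega$. By the theorem of Aubin and Yau, (i) applies to this manifold. By (ii), its developing image $\Omega$ is a translate of $\bD$.

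The statement about the dividing group was explained after Definition~\ref{def:D}.
\end{proof}

\appendix
\section{List of the symmetric domains}\label{sec:list}

The table shows, up to local isomorphism, the flag manifolds to which Theorem~\ref{thm:real} applies, with the group $H_\bD$ \cite{Nag}. The second row and the four Shilov boundaries are the cases of \cite{CG} and \cite{Gal1}, for which Sections~\ref{sec:orbits} and~\ref{sec:symmetric} give a new proof in the divisible case.

\begin{center}
\begin{tabular}{l|l|l}
$G$ & $\F$ & $H_\bD$\\ \hline
$\SL(p+q,\bR)$, $p,q\geq2$ & $p$--planes & $\SO(p,q)$\\
$\SO(p+1,q+1)$, $p,q\geq1$, $p+q\geq3$ & isotropic lines & $\SO(p,1)\times\SO(1,q)$\\
$\SO(n,n)$, $n\geq4$ & isotropic $n$--planes & $\SO(n,\bC)$\\
$E_{6(6)}$ & dimension $16$ & $\Sp(2,2)$\\
$E_{7(7)}$ & dimension $27$ & $\SL(4,\bH)$\\
$\Sp(2n,\bR)$, $n\geq2$ & Shilov boundary & $\bR\times\SL(n,\bR)$\\
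$\SU(n,n)$, $n\geq2$ & Shilov boundary & $\bR\times\SL(n,\bC)$\\
$\SO^*(4n)$, $n\geq2$ & Shilov boundary & $\bR\times\SL(n,\bH)$\\
$E_{7(-25)}$ & Shilov boundary & $\bR\times E_{6(-26)}$
\end{tabular}
\end{center}

For the groups in Theorem~\ref{thm:B}, the only other flag manifolds with a proper divisible domain are the real projective spaces, with $G$ locally isomorphic to $\SL(n,\bR)$, and the compact Hermitian symmetric spaces, with $G$ complex.

\end{document}
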